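\documentclass[12pt, oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ord}{\operatorname{ord}}

\title[Total Positivity for Intrinsic Mirrors]{Total Positivity and the Conifold Point for Intrinsic Mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,D)$ be a simple normal crossings anticanonical pair whose boundary is maximal and supports an ample divisor. We prove that every fibre of its Keel-White-Yu mirror family over a positive real point has a totally positive part: the real points at which all theta functions are positive form a connected, Zariski dense set. The superpotential has a unique minimum on this set, whose value is the exponential growth rate of the classical period. If the mirror is smooth along its totally positive part, then this part is a connected component of the real locus, is diffeomorphic to $\RR^n$, and is the Lefschetz thimble of that minimum. We assume no open torus, cluster structure or toric degeneration, and $X$ may be irrational.
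\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry predicts two distinguished cycles in the mirror of a Fano or log Calabi-Yau variety. One is a compact torus, mirror to a point. Its periods are the traces of the Frobenius structure theorem, which Johnston \cite{J} identifies with counts of rational curves and with quantum periods. The other is mirror to the structure sheaf. It should be a copy of $\RR^n$ made of positive real points, and it should be the Lefschetz thimble of a single critical point of the superpotential, the \emph{conifold point}. It is the domain of integration in the Gamma conjecture \cite{GI,AGIS}. For a Laurent polynomial mirror one takes the positive orthant. The intrinsic mirrors of \cite{GS,KWY} are spectra of rings defined by curve counts, and from their definition it is not clear that they have any real points. In this paper we construct the second cycle for them.

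Let $X$ be a smooth connected complex projective variety of dimension $n$, and let $D=D_1+\dots+D_r$ be a simple normal crossings divisor with $K_X+D\sim 0$. We assume that $D$ has a zero-dimensional stratum, and that $L=\sum l_iD_i$ is very ample for some integers $l_i>0$. Thus $U=X\setminus D$ is affine. We also assume that every nonempty intersection of the $D_i$ is connected, which can be arranged by blowing up strata without changing $U$.

Fix a homomorphism $q\colon N_1(X,\ZZ)\to\RR_{>0}$. Specializing the mirror algebra of \cite{KWY} at $q$ gives an $\RR$-algebra $R$ with a basis of theta functions $\vartheta_p$, indexed by the integral points of the skeleton $B$ of $U$. We write $V=\operatorname{Spec}R$, and $\langle g\rangle$ for the coefficient of $\vartheta_0=1$ in $g\in R$. Let $\vartheta_i$ be the theta function of $D_i$. The \emph{totally positive part} of $V$ and the \emph{superpotential} with coefficients $a\in\RR^r_{>0}$ are
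\[
V_+=\{x\in V(\RR) : \vartheta_p(x)\ge 0\text{ for all }p\in B(\ZZ)\},\qquad W_a=a_1\vartheta_1+\dots+a_r\vartheta_r .
\]

\begin{theorem}\label{main}
For every $q$ and $a$ as above, the following hold.
\begin{enumerate}
\item The set $V_+$ is path connected, and every theta function is strictly positive on it. It contains a connected component of the smooth real locus $V^{sm}(\RR)$, and is Zariski dense in $V$.
\item The function $W_a$ attains its minimum $T(a)$ on $V_+$ at a unique point $x_a$, and
\[
T(a)=\limsup_{m\to\infty}\,\langle W_a^m\rangle^{1/m}.
\]
\item Suppose that $V$ is smooth at the points of $V_+$. Then $V_+$ is a connected component of $V(\RR)$ and is diffeomorphic to $\RR^n$. The point $x_a$ is the only critical point of $W_a$ on $V_+$, and it is nondegenerate.
\end{enumerate}
\end{theorem}

The fibres of $W_a$ are the expected mirrors of anticanonical Calabi-Yau divisors. Part (3) gives them a conifold degeneration with a real vanishing sphere.

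\begin{corollary}\label{thimble}
Suppose that $V$ is smooth at the points of $V_+$. Then $W_a^{-1}(T(a))$ has an ordinary double point at $x_a$, and $V_+$ is its Lefschetz thimble over $[T(a),\infty)$. For every $u>T(a)$, the set $V_+\cap W_a^{-1}(u)$ is a connected component of the real locus of $W_a^{-1}(u)$, diffeomorphic to $S^{n-1}$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The theorem applies to irrational varieties. Take a smooth cubic threefold, a plane cutting it in a triangle of lines, and two general hyperplane sections containing the triangle. Blowing up the lines, and then strata, gives a pair as above. Here $U$ contains no open torus, by \cite{CG}.
\item Two questions are left open. We do not determine the topological type of $V_+$ when it meets the singular locus of $V$. We also do not evaluate the period over $V_+$, so we provide the cycle in the Gamma conjecture but do not prove the conjecture.
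\end{enumerate}
\end{remark}

One example will accompany us.

\begin{example}\label{cubic}
Let $X$ be a cubic surface, $D$ a triangle of lines, and $q=1$. By \cite{GHKS}, the mirror is
\[
\vartheta_1\vartheta_2\vartheta_3=\vartheta_1^2+\vartheta_2^2+\vartheta_3^2+8(\vartheta_1+\vartheta_2+\vartheta_3)+28 .
\]
This is the Fricke relation of the sphere with four cusps. Its real locus contains a copy of Teichm\"uller space, and one may regard $V_+$ as the analogue of that space for an arbitrary pair.
\end{example}

For Fano pairs, the correspondence between classical and quantum periods proved in \cite{J} turns part (2) into a statement about Gromov-Witten invariants.

\begin{corollary}\label{fano}
Suppose in addition that $X$ is Fano, and take $q=1$. Then the radius of convergence of the regularized quantum period of $X$ is the reciprocal of the minimum of $\vartheta_1+\dots+\vartheta_r$ on $V_+$.
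\end{corollary}

Section \ref{sec2} collects the properties of the mirror algebra that we use. Section \ref{sec3} proves three estimates for products of theta functions, two from the geometry of rational curves and one from Izumi's inequality. In Section \ref{sec4} we fix $b\in B$ and ask which monomials in $\vartheta_1,\dots,\vartheta_r$ contribute most to the coefficient of $\vartheta_p$ in $e^{tW_a}$, when $t$ is large and $p$ is close to $tb$. The normalized exponents of these monomials are the coordinates of a point $f_a(b)\in V_+$. The map $f_a\colon B\to V_+$ has odd degree, and $W_a\circ f_a$ is nondecreasing along rays. In Section \ref{sec5} we deduce Theorem \ref{main}: a second critical point would produce homology in a pair of star-shaped subsets of $B$. Section \ref{sec6} treats Fano pairs and the Gross-Siebert algebra.

\subsection{Related Work}

Total positivity for reductive groups and flag varieties is due to Lusztig \cite{Lus}; see \cite{GKL} for its topology. Fock and Goncharov \cite{FG} developed it for cluster varieties, whose theta functions are positive by \cite{GHKK}. Galkin \cite{Gal} proved existence, uniqueness and nondegeneracy of the conifold point of a Laurent polynomial with positive coefficients whose Newton polytope has the origin in its interior. In these settings the positive part is the positive orthant of a torus chart. The growth rate in Corollary \ref{fano} is the A-model conifold value of \cite{GHIKLS}.

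For toric degenerations, positive real loci near the degenerate fibre are studied in \cite{Arg,AGIS,BH}. Theorem \ref{main} concerns all positive $q$, however far from that fibre. Budur \cite{Bud} studies the same class of pairs as we do, with a mirror defined by formal loops, and determines its loop cohomology and compares it with the Gross-Siebert mirror when it is smooth.

The idea of obtaining positive characters of a ring as limits of ratios of structure constants goes back to Kerov and Vershik. The closest result of this kind that we know is that of Lecouvey and Tarrago \cite{LT}, who parametrize such characters for representation rings by weight polytopes. The remaining ingredients are Laplace's method and, in Lemma \ref{return}, an analogue of the factorization map of a zastava space \cite{FM}.

\section{The Mirror Algebra and its Trace}\label{sec2}

Since intersections of components of $D$ are connected, the skeleton is the subset
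\[
B=\Big\{b\in\RR^r_{\ge0} : \bigcap_{b_i>0}D_i\neq\emptyset\Big\},
\]
a union of faces of the orthant, and $B(\ZZ)=B\cap\ZZ^r$. All its maximal cones have dimension $n$; see \cite{KX}. By adjunction, each cone of dimension $n-1$ lies in exactly two maximal cones. Hence $B$ has a fundamental class $[B]$ in Borel-Moore homology with $\ZZ/2$ coefficients.

For $k\in\RR^r$ put $|k|=\sum|k_i|$ and $L(k)=\sum l_ik_i$. The letter $C$ denotes positive constants depending only on $(X,D,L,q)$, which may change from line to line. Since $L$ is ample, every effective curve class $\beta$ satisfies
\begin{equation}\label{ample}
\sum_i|D_i\cdot\beta|+|\log q(\beta)|\le C\,L\cdot\beta .
\end{equation}

The product in $R$ is
\[
\vartheta_p\vartheta_{p'}=\sum_{p'',\beta}\chi(p,p',p'',\beta)\,q(\beta)\,\vartheta_{p''},
\]
where $\chi(p,p',p'',\beta)$ counts non-archimedean disks of effective class $\beta$. We use the following properties of the construction of \cite{KWY}; see Construction 1.10 and Theorem 1.12 there, and \cite{KY} for the case in which $U$ contains an open torus.
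\begin{enumerate}
\item[(P1)] The numbers $\chi$ are nonnegative integers and the sum is finite. The product is commutative and associative, with unit $\vartheta_0$.
\item[(P2)] If $\chi(p,p',p'',\beta)\ne0$, then $D_i\cdot\beta=p_i+p_i'-p_i''$ for all $i$.
\item[(P3)] The number $\chi(p,p',p'',0)$ is $1$ if $p$ and $p'$ lie in a common cone and $p''=p+p'$, and is $0$ otherwise.
\item[(P4)] The scheme $V_\CC$ is normal.
\item[(P5)] For $m\ge2$ and nonzero $p_1,\dots,p_m$, we have
$\langle\vartheta_{p_1}\cdots\vartheta_{p_m}\rangle=\sum_\beta\eta(p_1,\dots,p_m,\beta)q(\beta)$.
\end{enumerate}
Property (P2) is equivariance for the boundary torus, and (P3) says that the central fibre is a Stanley-Reisner scheme. In (P5), $\eta$ is the naive count of \cite[Definition 1.1]{KY}, which needs no torus; see \cite[Section 5]{J}. One fixes general points $w_1,\dots,w_m,w_{out}\in\PP^1$ and a general point $x\in U$. Then $\eta$ is the number of maps $\PP^1\to X$ of class $\beta$ which send $w_{out}$ to $x$, have contact order $p_j$ with $D$ at $w_j$, and meet $D$ nowhere else. Property (P5) is the case of output $0$ in the definition of the structure constants. In that case the cap attached to a disk maps to a torus, so it has constant tropicalization, and the capped curve lies in $X$.

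For $K\in\ZZ^r_{\ge0}$ write
\[
\vartheta^K=\vartheta_1^{K_1}\cdots\vartheta_r^{K_r}=\sum_p c(K,p)\,\vartheta_p .
\]
By (P1)--(P3) and \eqref{ample}, we have $c(K,p)\ge0$ and $c(p,p)=1$, and
\begin{equation}\label{support}
c(K,p)>0\quad\Longrightarrow\quad |K-p|\le C\,\big(L(K)-L(p)\big).
\end{equation}
Induction on $L(p)$ shows that $\vartheta_1,\dots,\vartheta_r$ generate $R$. We use them to regard $V$ as a closed subscheme of $\Aff^r$. Then $V_+$ is a closed subset of $\RR^r_{\ge0}$, on which $W_a$ is a proper linear function.

Inserting the factor $s^{L\cdot\beta}$ in the product defines a flat family $\mathcal V\subset\Aff^r\times\Aff^1_s$. For $s\neq0$, the map $x_i\mapsto s^{l_i}x_i$ identifies $V$ with the fibre $\mathcal V_s$. The fibre $\mathcal V_0$ is the reduced union of the coordinate subspaces $\Aff^\sigma$, for $\sigma$ a maximal cone of $B$, and $\vartheta_p$ restricts to the monomial $x^p$ on it. A flat family over $\Aff^1$ which is normal away from one reduced fibre is normal, so $\mathcal V_\CC$ is normal. Moreover, the associated graded ring of $R_\CC$ for the filtration by $L(p)$ is reduced, with degree zero part $\CC$. So $R_\CC$ has no nontrivial idempotents, and $V_\CC$ is irreducible by (P4).

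\section{Estimates for Products of Theta Functions}\label{sec3}

Positivity of the structure constants does not by itself produce positive points. The Hermite polynomials form a basis of $\RR[x]$ with nonnegative structure constants, and at every real number one of them is negative. What rules this out for the mirror algebra is an exponential bound on the numbers $c(K,p)$, which we derive from (P5).

Embed $X$ in $\PP^N$ by $|L|$, so that the coordinate $y_0$ cuts out the divisor $L$. For $x\in U$ let $\hat x\in\CC^{N+1}$ be its lift with $y_0=1$. Let $\Aff_d(x)$ be the affine space, of dimension $(N+1)d$, of polynomial maps
\[
\gamma(w)=\hat x\,w^d+(\text{lower order terms})\in\CC^{N+1}[w].
\]
A map $\PP^1\to X$ of degree $d$ sending $\infty$ to $x$ is given by a unique point of $\Aff_d(x)$.

\begin{lemma}\label{bezout}
We have $\langle\vartheta^K\rangle\le e^{C|K|}$ for all $K$.
\end{lemma}

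\begin{proof}
We may assume $|K|\ge2$ and apply (P5) with $w_{out}=\infty$. The curves counted have $D_i\cdot\beta=K_i$, and hence degree $d=L(K)$. Choose $\delta$ such that $X$ and all $D_i$ are cut out in $\PP^N$ by equations of degree at most $\delta$. Require $\gamma\in\Aff_d(x)$ to map into the cone over $X$, and to send each $w_j$ into the cone over the prescribed $D_i$. These are equations of degree at most $\delta$ on $\Aff_d(x)$.

A solution close to a counted curve has no base point and has the same class, so it meets $D$ only at the $w_j$ and is again counted. Thus the counted curves are isolated solutions. By B\'ezout's inequality there are at most $\delta^{(N+1)d}$ of them, in all classes together. Each has weight $q(\beta)\le e^{Cd}$ by \eqref{ample}.
\end{proof}

\begin{lemma}\label{return}
For each $p\in B(\ZZ)$ there is $K(p)\in\ZZ^r_{\ge0}$ with
\[
|K(p)|\le C|p|,\qquad\langle\vartheta_p\,\vartheta^{K(p)}\rangle\ge e^{-C|p|}.
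\]
\end{lemma}

\begin{proof}
Take $K(0)=0$, and assume $p\ne0$. We first construct a family of curves with contact order $p$, and then show that their other intersections with $D$ lie at general points of the domain.

For small $\epsilon>0$ the pair $(X,D-\epsilon L)$ is klt and log Fano, so $X$ is rationally connected \cite{Zh}. For each zero-dimensional stratum $y$ fix a map $g_y\colon\PP^1\to X$ with $g_y(0)=y$ and $g_y^*T_X$ ample \cite[IV.3.9]{Kol}. Choose $y$ whose cone contains $p$, put $m=\max_i p_i$, and let $g_0(w)=g_y(w^{m+1})$. Its class $\beta$ satisfies $L\cdot\beta\le C|p|$.

Let $\mathcal H$ be the space of maps $g\colon\PP^1\to X$ of class $\beta$ such that all summands of $g^*T_X$ have degree at least $m+1$. It contains $g_0$ and is smooth of dimension $D\cdot\beta+n$. Let $J_mX$ be the space of $m$-jets in $X$. Since $H^1(g^*T_X(-m-2))=0$, for each $w\neq0$ the map
\[
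\mathcal H\to J_mX\times X,\qquad g\mapsto(m\text{-jet of }g\text{ at }0,\ g(w))
\]
is smooth. The jets with contact order exactly $p_i$ along every $D_i$ form a smooth subvariety of $J_mX$ of codimension $|p|$. Its closure contains the constant jet at $y$, which is the jet of $g_0$. Its preimage $M\subset\mathcal H$ is therefore nonempty and smooth, and evaluation at any $w\ne0$ is a smooth map $M\to X$.

By generic smoothness, a general member of $M$ meets $D$ away from $w=0$ transversally and at smooth points of $D$. Replace $M$ by the open subset where this holds. Each member then has $K_i=D_i\cdot\beta-p_i$ such intersections with $D_i$, and $|K|\le C|p|$. For general $x\in U$, the subvariety $M_x=\{g\in M:g(\infty)=x\}$ has dimension $D\cdot\beta-|p|=|K|$.

The variety $U$ has log Kodaira dimension zero, so for very general $x$ no nonconstant map $\Aff^1\to U$ passes through $x$. For such $x$, let $Z$ be the closure of $M_x$ in $\Aff_d(x)$, where $d=L\cdot\beta$. The action $\gamma(w)\mapsto\lambda^d\gamma(w/\lambda)$ contracts $Z$ to the point $\hat xw^d$. The map $\gamma\mapsto y_0(\gamma)$ from $Z$ to the space of monic polynomials of degree $d$ is equivariant. If $y_0(\gamma)=w^d$, then $\gamma$ defines a map $\PP^1\setminus\{0\}\to U$ through $x$. That map is constant, so $\gamma=\hat xw^d$. By the graded Nakayama lemma, $\gamma\mapsto y_0(\gamma)$ is finite on $Z$, and its image has dimension $|K|$.

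On $M_x$ the polynomial $y_0(\gamma)$ is determined by the positions of the $|K|$ transversal intersections, so these positions are general. The count $\eta$ in class $\beta$ is therefore at least one. By (P5) and \eqref{ample}, $\langle\vartheta_p\vartheta^K\rangle\ge q(\beta)\ge e^{-C|p|}$.
\end{proof}

\begin{corollary}\label{expbound}
We have $c(K,p)\le e^{C|K|}$ for all $K$ and $p$. For each $x\in V_+$ there is a constant $C_x$ such that $e^{-C_x|p|}\le\vartheta_p(x)\le e^{C_x|p|}$ for all $p$.
\end{corollary}

\begin{proof}
By (P1), $c(K,p)\,\langle\vartheta_p\vartheta^{K(p)}\rangle\le\langle\vartheta^{K+K(p)}\rangle$. If $c(K,p)>0$ then $|p|\le C|K|$ by \eqref{support}, and the two lemmas give the first claim. For $x\in V_+$ we have $\vartheta_p(x)\,x^{K(p)}\ge\langle\vartheta_p\vartheta^{K(p)}\rangle$ and $\vartheta_p(x)\le x^p$, which give the second.
\end{proof}

Our last estimate extends the rule $\vartheta_p\vartheta_{p'}=\vartheta_{p+p'}+\cdots$ to points which are only close to a common cone. For a maximal cone $\sigma$, let $d_\sigma(p)$ be the sum of those coordinates of $p$ which vanish identically on $\sigma$.

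\begin{lemma}\label{izumi}
Let $p,p'\in B(\ZZ)$, let $\sigma$ be a maximal cone, and put $d=d_\sigma(p)+d_\sigma(p')$. There is $p''\in B(\ZZ)$ with $|p''-p-p'|\le Cd$ such that the coefficient of $\vartheta_{p''}$ in $\vartheta_p\vartheta_{p'}$ is at least $e^{-Cd}$.
\end{lemma}

\begin{proof}
Izumi's inequality \cite{Iz,Rees} states that if $y$ is a closed point of a normal complex variety and $v$ is a divisorial valuation centred at $y$, then $v\le C\ord_y$ on the local ring at $y$. Here $\ord_y$ is the order with respect to the maximal ideal, and $C$ depends on $v$. It follows that $\ord_E\le C\ord_y$ for a prime divisor $E$ through $y$: take for $v$ the order at a point over $y$ of the strict transform of $E$ in a resolution.

Apply this to $\mathcal V_\CC$ and $E=\Aff^\sigma$. Let $y\in E$ be the point with $y_i=1$ if $i$ is a ray of $\sigma$ and $p_i>0$, and $y_i=0$ otherwise. Only finitely many pairs $(E,y)$ arise, so the constant is uniform. The point $y$ lies on the coordinate subspace of $\mathcal V_0$ spanned by the support of $p$. On that subspace $\vartheta_p$ is the monomial $x^p$, which has order $d_\sigma(p)$ at $y$. Hence $\ord_y\vartheta_p\le d_\sigma(p)$ and $\ord_E\vartheta_p\le Cd_\sigma(p)$.

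The same holds for $p'$, so $\ord_E(\vartheta_p\vartheta_{p'})\le Cd$. As $s$ vanishes on $E$, the product has a nonzero term $\chi(p,p',p'',\beta)q(\beta)s^{L\cdot\beta}\vartheta_{p''}$ with $L\cdot\beta\le Cd$. Now use (P1), (P2) and \eqref{ample}.
\end{proof}

\section{Mapping the Skeleton to the Mirror}\label{sec4}

\begin{definition}
For $k\in\RR^r_{\ge0}$ and $b\in B$, let $G(k,b)\in[-\infty,\infty)$ be the upper limit of $t^{-1}\log c(K,p)$ as the integer $t$ tends to infinity, $K/t\to k$ and $p/t\to b$.
\end{definition}

By definition, $G$ is upper semicontinuous and positively homogeneous of degree one, and each value is a limit along some sequence $(t,K,p)$. From $c(p,p)=1$, Corollary \ref{expbound} and \eqref{support} we get
\begin{equation}\label{Gbounds}
G(b,b)\ge0,\qquad G(k,b)\le C|k|,\qquad G(k,b)>-\infty\ \Rightarrow\ |k-b|\le C\big(L(k)-L(b)\big).
\end{equation}

\begin{proposition}\label{concave}
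For every cone $\sigma$ of $B$, the function $G$ is concave on $\RR^r_{\ge0}\times\sigma$.
\end{proposition}

\begin{proof}
We may assume that $\sigma$ is maximal. By homogeneity, it suffices to prove that $G(k+k',b+b')\ge G(k,b)+G(k',b')$ for $b,b'\in\sigma$, when the right side is finite. Given $\delta>0$, choose $t>1/\delta$, $K$ and $p$ such that $(K/t,p/t)$ is within $\delta$ of $(k,b)$ and $\log c(K,p)\ge t(G(k,b)-\delta)$. Choose $(t',K',p')$ in the same way for $(k',b')$. Properties (P1) and (P3) give $c(mK,mp)\ge c(K,p)^m$, so after passing to multiples we may assume $t=t'$.

Now $d_\sigma(p)+d_\sigma(p')\le2\delta t$. Lemma \ref{izumi} gives $p''$ with $|p''-p-p'|\le C\delta t$ and
\[
c(K+K',p'')\ge c(K,p)\,c(K',p')\,e^{-C\delta t}.
\]
Let $\delta$ tend to zero.
\end{proof}

For $a\in\RR^r_{>0}$ define
\[
H_a(k)=\sum_ik_i(1+\log a_i-\log k_i),\qquad k\in\RR^r_{\ge0}.
\]
This function is continuous and strictly concave, and $H_a(k)/|k|\to-\infty$ as $|k|\to\infty$. Suppose that $\Phi\colon\RR^r_{\ge0}\to[-\infty,\infty)$ is concave, upper semicontinuous, bounded above by a multiple of $|k|$, and not identically $-\infty$. Then $H_a+\Phi$ has a unique maximizer $k^*$. The next lemma turns such maximizers into points of the mirror. We write $k/a$ for the vector $(k_i/a_i)$.

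\begin{lemma}\label{laplace}
Let $\Phi$ and $k^*$ be as above. For $t$ in a sequence tending to infinity, let $\lambda_t\colon R\to\RR$ be linear forms which are nonnegative on all theta functions. Assume that:
\begin{enumerate}
\item $\lambda_t(\vartheta^K)\le e^{C'|K|}$ for a constant $C'$;
\item $\limsup t^{-1}\log\lambda_t(\vartheta^{K_t})\le\Phi(k)$ whenever $K_t/t\to k$;
\item $t^{-1}\log\lambda_t(\vartheta^{K_t})\to\Phi(k^*)$ for some sequence with $K_t/t\to k^*$.
\end{enumerate}
Then $k^*/a\in V_+$. Moreover, $g(k^*/a)=0$ for every $g\in R$ such that all $\lambda_t$ vanish on $gR$.
\end{lemma}

\begin{proof}
Define linear forms on $R$ by
\[
\Lambda_t(g)=\frac1{Z_t}\sum_K\frac{(ta)^K}{K!}\lambda_t(g\,\vartheta^K),\qquad Z_t=\sum_K\frac{(ta)^K}{K!}\lambda_t(\vartheta^K).
\]
The series converge by (1), because monomials span $R$. By (P1), $\Lambda_t$ is nonnegative on theta functions.

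Put $S=H_a(k^*)+\Phi(k^*)$. By Stirling's formula, $(ta)^K/K!$ is at most $e^{tH_a(K/t)}$, and is equal to it up to a factor polynomial in $|K|$. So $Z_t\ge e^{tS-o(t)}$ by (3). Fix $\delta>0$. There is $\gamma>0$ such that, for large $t$, every term of $Z_t$ with $|K/t-k^*|\ge\delta$ is at most $e^{tS-\gamma(t+|K|)}$. For $|K|/t$ large this follows from (1). On the remaining compact range it follows from (2) and the uniqueness of $k^*$.

Regard the terms of $Z_t$, divided by $Z_t$, as a probability distribution for $K$. We have shown that all moments of $K/t$ converge to those of the point $k^*$. Shifting the summation index shows that $\Lambda_t(\vartheta^J)$ is the expectation of
\[
\prod_i\frac{K_i(K_i-1)\cdots(K_i-J_i+1)}{(ta_i)^{J_i}},
\]
so $\Lambda_t(\vartheta^J)\to(k^*/a)^J$ for every $J\in\ZZ^r_{\ge0}$. Thus $\Lambda_t$ converges pointwise on $R$ to an algebra homomorphism with $\vartheta_i\mapsto k_i^*/a_i$. Both assertions follow.
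\end{proof}

By Proposition \ref{concave} and \eqref{Gbounds}, we may take $\Phi=G(\cdot,b)$. Let $k_a(b)$ be the maximizer of $H_a+G(\cdot,b)$, let $S_a(b)$ be the maximum, and put
\[
f_a(b)=k_a(b)/a .
\]

\begin{proposition}\label{map}
The point $f_a(b)$ lies in $V_+$ and depends continuously on $(a,b)$. The map $f_a\colon B\to V_+$ is proper, uniformly for $a$ in a compact set. For each $b$, the function $\rho\mapsto W_a(f_a(\rho b))$ is nondecreasing on $[0,\infty)$, and its value at $0$ is $S_a(0)$.
\end{proposition}

\begin{proof}
Choose a sequence $(t,K_t,p_t)$ which computes $G(k_a(b),b)$, and let $\lambda_t$ be the coefficient of $\vartheta_{p_t}$. Lemma \ref{laplace} gives $f_a(b)\in V_+$. Properness will follow from continuity and the inequality $L(b)\le L(k_a(b))$ of \eqref{Gbounds}.

For $(a,b)$ in a compact set the maximizers $k=k_a(b)$ are bounded, because $H_a(k)+C|k|\ge H_a(b)$. Hence $S_a(b)$ is upper semicontinuous in $b$, and is continuous in $a$ locally uniformly in $b$. By Proposition \ref{concave}, $S_a$ is a finite concave function on each cone of $B$. Such a function on a polyhedral cone is lower semicontinuous \cite[Theorem 10.2]{Roc}. So $S_a(b)$ is continuous in $(a,b)$. As $G$ is upper semicontinuous, a limit of maximizers is a maximizer. By uniqueness, $k_a(b)$ is continuous.

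For the last assertion, note that $W_a(f_a(b))=|k_a(b)|$ and $H_a(\mu k)=\mu H_a(k)-|k|\,\mu\log\mu$. Put $s(\rho)=S_a(\rho b)$. Testing the maximum at $\mu\rho b$ on the vector $\mu k_a(\rho b)$ gives
\[
s(\mu\rho)\ge\mu s(\rho)-|k_a(\rho b)|\,\mu\log\mu\qquad(\mu>0),
\]
with equality at $\mu=1$. For $\rho=0$, differentiating at $\mu=1$ gives $|k_a(0)|=s(0)$. For $\rho>0$, the concave function $s$ is touched from below at $\rho$ by a smooth function. It is therefore differentiable there, and
\[
|k_a(\rho b)|=s(\rho)-\rho s'(\rho).
\]
The right side is the value at $0$ of the tangent line to $s$ at $\rho$. It is nondecreasing in $\rho$ because $s$ is concave.
\end{proof}

Each connected component $O$ of $V^{sm}(\RR)$ is an $n$-manifold, open in $V(\RR)$. The \emph{degree} of $f_a$ over $O$ is the restriction of $f_{a*}[B]$ to $H_n^{BM}(O;\ZZ/2)=\ZZ/2$. It does not depend on $a$, since the maps $f_a$ are properly homotopic.

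\begin{proposition}\label{degree}
There is a connected component $O$ of $V^{sm}(\RR)$ over which $f_a$ has degree one. In particular $O\subset V_+$.
\end{proposition}

\begin{proof}
Take $a_i=\epsilon^{l_i}$ with $\epsilon>0$ small. Then $k_a\colon B\to\RR^r$ is the map $f_a$ followed by the identification of $V$ with $\mathcal V_\epsilon$. We have $H_a(k)=H_{\mathbf 1}(k)-|\log\epsilon|\,L(k)$, where $\mathbf 1=(1,\dots,1)$. Comparing $k=k_a(b)$ with the competitor $b$ gives
\[
|\log\epsilon|\,\big(L(k)-L(b)\big)\le H_{\mathbf 1}(k)+C|k|-H_{\mathbf 1}(b).
\]
The function $H_{\mathbf 1}(k)+C|k|$ is bounded above. By \eqref{Gbounds}, $k_a$ therefore converges to the inclusion $B\subset\RR^r$ as $\epsilon\to0$, uniformly on compact sets.

Let $b_0$ be an interior point of a maximal cone $\sigma$, and let $\pi\colon\RR^r\to\RR^\sigma$ be the projection. The family $\mathcal V$ is flat, and near $b_0$ its central fibre is $\Aff^\sigma$. By the implicit function theorem there is a box $Q$ around $b_0$ such that, for small $\epsilon$, the set $\mathcal V_\epsilon(\RR)\cap Q$ consists of smooth points and is a graph over $\pi(Q)$. Let $y_\epsilon$ be its point over $b_0$, so that $y_\epsilon\to b_0$.

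Fix a small closed ball $\Delta$ around $b_0$ in the interior of $\sigma$. The preimages $k_a^{-1}(y_\epsilon)$ lie in a fixed compact set, since $L(b)\le L(k_a(b))$. So for small $\epsilon$ they lie in the interior of $\Delta$, and $k_a(\Delta)\subset Q$. On $\Delta$ the map $\pi\circ k_a$ is close to the identity, so it has degree one at $b_0$. We take for $O$ the component corresponding to $y_\epsilon$. A proper map of nonzero degree is surjective, so $O\subset f_a(B)\subset V_+$.
\end{proof}

\section{The Totally Positive Part}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
Strict positivity of the theta functions on $V_+$ is part of Corollary \ref{expbound}. By Proposition \ref{degree}, $V_+$ contains a component $O$ of $V^{sm}(\RR)$, which is Zariski dense because $V_\CC$ is irreducible. Set
\[
x_a=f_a(0),\qquad k=k_a(0),\qquad T(a)=W_a(x_a)=|k|=S_a(0).
\]
All coordinates of $x_a$ and $k$ are positive. Steps 1 and 2 prove (2), Step 3 completes the proof of (1), and Steps 4 and 5 prove (3).

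\medskip
\textbf{Step 1: The point $x_a$ is the unique minimum}

The equality $H_a(k)+G(k,0)=|k|$ can be rewritten as
\begin{equation}\label{value}
G(k,0)=\sum_ik_i\log x_{a,i}.
\end{equation}
Let $x\in V_+$. By Corollary \ref{expbound}, $x^K\ge c(K,p)\vartheta_p(x)\ge c(K,p)e^{-C_x|p|}$. Letting $K/t\to k$ and $p/t\to0$, we get $G(k,0)\le\sum k_i\log x_i$. With $u_i=x_i/x_{a,i}$ this says that $\sum k_i\log u_i\ge0$, and so
\begin{equation}\label{growth}
W_a(x)-T(a)=\sum_ik_i(u_i-1)\ge\sum_ik_i(u_i-1-\log u_i).
\end{equation}
The right side is positive for $x\ne x_a$. Near $x_a$ it is at least a positive multiple of $|x-x_a|^2$.

\medskip
\textbf{Step 2: Growth of the classical period}

Evaluating the theta expansion of $W_a^m$ at $x_a$ gives $\langle W_a^m\rangle\le T(a)^m$. For the converse, choose a sequence $(t,K_t,p_t)$ which computes $G(k,0)$, and put $K_t'=K_t+K(p_t)$. Since $|p_t|=o(t)$, Lemma \ref{return} gives
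\begin{equation}\label{exact}
K'_t/t\to k,\qquad\langle\vartheta^{K_t'}\rangle\ge c(K_t,p_t)\,e^{-C|p_t|}=e^{tG(k,0)-o(t)}.
\end{equation}
Let $m=|K_t'|$, so that $m/t\to T(a)$. By Stirling's formula and \eqref{value},
\[
\langle W_a^m\rangle\ge\frac{m!}{K'_t!}\,a^{K_t'}\langle\vartheta^{K'_t}\rangle\ge\exp\big(t\,T(a)\log T(a)-o(t)\big)=T(a)^{m}e^{-o(m)}.
\]

\medskip
\textbf{Step 3: A path from any point of $V_+$ to $x_a$}

Fix $x\in V_+$. For $\epsilon\ge0$ let $\lambda^\epsilon$ be the linear form on $R$ with $\lambda^\epsilon(\vartheta_p)=\vartheta_p(x)e^{-\epsilon L(p)}$. Every $\vartheta_{p''}$ occurring in $\vartheta_p\vartheta_{p'}$ has $L(p'')\le L(p)+L(p')$. Hence
\[
\lambda^\epsilon(\vartheta^{K+K'})\ge\lambda^\epsilon(\vartheta^K)\,\lambda^\epsilon(\vartheta^{K'}),\qquad x^Ke^{-\epsilon L(K)}\le\lambda^\epsilon(\vartheta^K)\le x^K .
\]
Let $G_\epsilon(h)$ be the upper limit of $t^{-1}\log\lambda^\epsilon(\vartheta^K)$ as $t\to\infty$ and $K/t\to h$. This function is finite and upper semicontinuous. The first inequality makes it concave, by passing to multiples as in Proposition \ref{concave}. Let $h_\epsilon$ be the maximizer of $H_a+G_\epsilon$. Lemma \ref{laplace}, with $\lambda_t=\lambda^\epsilon$, shows that $h_\epsilon/a\in V_+$.

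We have $|G_\epsilon(h)-G_{\epsilon'}(h)|\le|\epsilon-\epsilon'|L(h)$, so $h_\epsilon$ is continuous in $\epsilon$. As $G_0(h)=\sum h_i\log x_i$, the path $h_\epsilon/a$ starts at $x$. It remains to show that it converges to $x_a$ as $\epsilon\to\infty$. The number of $p$ with $c(K,p)>0$ is polynomial in $|K|$, so Corollary \ref{expbound} gives
\[
G(h,0)\le G_\epsilon(h)\le\max_{b\in B}\big(G(h,b)+C_x|b|-\epsilon L(b)\big).
\]
Thus there are $b_\epsilon\in B$ with $L(b_\epsilon)\le L(h_\epsilon)$ and
\[
H_a(h_\epsilon)+G(h_\epsilon,b_\epsilon)+C_x|b_\epsilon|-\epsilon L(b_\epsilon)\ge S_a(0).
\]
By \eqref{Gbounds}, the $h_\epsilon$ are bounded and $b_\epsilon\to0$. By upper semicontinuity, every limit point of $h_\epsilon$ maximizes $H_a+G(\cdot,0)$, and so equals $k$. Hence $V_+$ is path connected.

\medskip
\textbf{Step 4: No other nondegenerate critical point on $O$}

Suppose that $x\in O$ is a nondegenerate critical point of $W_a$, of index $j$, with $u=W_a(x)>T(a)$. Choose coordinates $(\xi,\zeta)\in\RR^j\times\RR^{n-j}$ on $O$ near $x$ in which $W_a=u-\|\xi\|^2+\|\zeta\|^2$. Take $\delta>0$ small, with $\delta<u-T(a)$, and put
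\[
E_\pm=\{y\in V(\RR):W_a(y)<u\pm\delta\}.
\]
We use $\ZZ/2$ coefficients. The disk $\{\xi=0,\ \|\zeta\|^2<\delta\}$ is a submanifold of $O$, closed in $E_+$ and disjoint from $E_-$. Its Thom class defines $\gamma\in H^j(E_+,E_-)$. The disk $\{\zeta=0,\ \|\xi\|^2\le2\delta\}$ defines a class $z\in H_j(O\cap E_+,O\cap E_-)$. The two disks meet transversally in one point, so $\gamma(z)=1$.

By Poincar\'e duality, $z$ is the cap product of $[O]$ with a compactly supported \v Cech cohomology class on $O\cap(E_+\setminus E_-)$. Pull this class back by the proper map $f_a$ and cap it with $[B]$. Since $f_a$ has degree one over $O$, the projection formula shows that the result maps to $z$. Its image in
\[
H_j\big(f_a^{-1}(E_+),\,f_a^{-1}(E_-)\big)
\]
therefore pairs nontrivially with $f_a^*\gamma$. By Proposition \ref{map}, however, both sets $f_a^{-1}(E_\pm)$ contain $0$ and are star-shaped with respect to it, so this group is zero. We conclude that $W_a(x)=T(a)$, and then $x=x_a$ by Step 1.

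\medskip
\textbf{Step 5: The smooth case}

Assume that $V_+\subset V^{sm}(\RR)$. The set $V_+$ is connected and contains the component $O$, so $V_+=O$. It is thus open and closed in $V(\RR)$. By \eqref{growth}, $x_a$ is a nondegenerate minimum.

To exclude degenerate critical points we vary $a$. The conormal bundle
\[
\mathcal N=\{(x,a)\in V_+\times\RR^r : dW_a|_{T_xV_+}=0\}
\]
is a connected real analytic manifold of dimension $r$. The differential of its projection to $\RR^r$ is invertible at $(x,a)$ exactly when $x$ is a nondegenerate critical point of $W_a$. This holds at $(x_a,a)$, and hence on a dense subset of $\mathcal N$. So every $(x,a)\in\mathcal N$ with $a\in\RR^r_{>0}$ is a limit of nondegenerate pairs $(x',a')$ with $a'\in\RR^r_{>0}$. Step 4 gives $x'=f_{a'}(0)$, and by continuity $x=x_a$.

Thus $W_a$ is a proper function on $V_+$, bounded below, whose only critical point is a nondegenerate minimum. The Morse lemma and the gradient flow give a diffeomorphism $V_+\cong\RR^n$ under which $W_a=T(a)+\|\zeta\|^2$.
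\end{proof}

\begin{proof}[Proof of Corollary \ref{thimble}]
The complex Hessian of $W_a$ at $x_a$ is the complexification of the real one, so $x_a$ is an ordinary double point of its fibre. The statement on level sets follows from the end of Step 5. Give $V^{sm}(\CC)$ the K\"ahler metric induced from $\CC^r$. It is invariant under conjugation, so the gradient of $\operatorname{Re}W_a$ is tangent to $V_+$. Every point of $V_+$ flows down to $x_a$, and the ascending manifold of $x_a$ has dimension $n$. Hence that manifold, which is the Lefschetz thimble, equals $V_+$.
\end{proof}

\begin{example}
In Example \ref{cubic}, take $a=(1,1,1)$. At a singular point of $V$, and at a critical point of $W_a$, the three partial derivatives of the defining equation are equal. This gives $(x_1-x_2)(x_3+2)=0$ and its permutations. In the positive orthant we get $x_1=x_2=x_3=x$ with
\[
0=x^3-3x^2-24x-28=(x-7)(x+2)^2 .
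\]
The point $(7,7,7)$ is smooth. So part (3) of the theorem applies, although $V$ is singular at $(-2,-2,-2)$. The set $V_+$ is the component of $V(\RR)$ through $x_a=(7,7,7)$, and $T(a)=21$.
\end{example}

\section{Quantum Periods and the Logarithmic Mirror}\label{sec6}

Our pairs satisfy the hypotheses of \cite[Theorems 1.1 and 1.5]{J}. The divisor $L$ is nef, every component of $D$ is good, and strata of dimension at least two have connected boundary by \cite{KX}. Those theorems show that the coefficient of $\vartheta_0$ in a product of theta functions in the Gross-Siebert algebra is given by the counts $\eta$. By (P5), the two mirror algebras have the same traces.

\begin{proof}[Proof of Corollary \ref{fano}]
Put $W=\vartheta_1+\dots+\vartheta_r$. By \cite[Corollary 1.6]{J}, which builds on \cite{Man}, the regularized quantum period of $X$ is $\sum_m\langle W^m\rangle t^m$. Apply Theorem \ref{main}(2).
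\end{proof}

\begin{example}
The quantum period of the cubic surface is $e^{-6t}\sum_d\frac{(3d)!}{(d!)^4}t^d$. Its regularization has radius of convergence $1/(27-6)$, in agreement with the value $T(a)=21$ found above.
\end{example}

Finally, in the situation of Theorem \ref{main}(3) our results hold equally for the logarithmic mirror. Compare \cite[Theorem 1.9]{Bud} for the loop mirror.

\begin{corollary}
Suppose that $V$ is smooth at the points of $V_+$ for one positive $q$. Then the algebras of \cite{KWY} and \cite{GS} have the same structure constants.
\end{corollary}

\begin{proof}
Suppose that $g\in R$ satisfies $\langle gh\rangle=0$ for all $h\in R$. By \eqref{exact}, Lemma \ref{laplace} applies to $\lambda_t=\langle\,\cdot\,\rangle$ and $\Phi=G(\cdot,0)$. So $g(x_a)=0$ for all $a$. By Step 5, the points $x_a$ form the image in $V_+$ of a nonempty open subset of $\mathcal N$. This image is open, so $g=0$.

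Thus any finite set of rows of the matrix $\langle\vartheta_p\vartheta_{p'}\rangle$ is linearly independent at $q$, and hence before specialization. The trace pairing of the algebra of \cite{KWY} is therefore nondegenerate. As in \cite[Section 3]{J}, the traces of products of two and three theta functions then determine the multiplication.
\end{proof}

\begin{thebibliography}{GHIKLS}

\bibitem[AGIS]{AGIS} M. Abouzaid, S. Ganatra, H. Iritani and N. Sheridan, \emph{The Gamma and Strominger-Yau-Zaslow conjectures: a tropical approach to periods}, Geom. Topol. 24 (2020).

\bibitem[Arg]{Arg} H. Arg\"uz, \emph{Real loci in (log) Calabi-Yau manifolds via Kato-Nakayama spaces of toric degenerations}, Eur. J. Math. 7 (2021).

\bibitem[BH]{BH} S. Bai and S. Haney, \emph{On intrinsic homological mirror symmetry for toric degenerations}, arXiv:2609.21720.

\bibitem[Bud]{Bud} N. Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

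\bibitem[CG]{CG} C. H. Clemens and P. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).

\bibitem[FG]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[FM]{FM} M. Finkelberg and I. Mirkovi\'c, \emph{Semi-infinite flags I. Case of global curve $\PP^1$}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).

\bibitem[Gal]{Gal} S. Galkin, \emph{The conifold point}, arXiv:1404.7388.

\bibitem[GHIKLS]{GHIKLS} S. Galkin, J. Hu, H. Iritani, H. Ke, C. Li and Z. Su, \emph{Revisiting Gamma conjecture I: counterexamples and modifications}, arXiv:2405.16979.

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[GHKS]{GHKS} M. Gross, P. Hacking, S. Keel and B. Siebert, \emph{The mirror of the cubic surface}, arXiv:1910.08427.

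\bibitem[GI]{GI} S. Galkin and H. Iritani, \emph{Gamma conjecture via mirror symmetry},, Adv. Stud. Pure Math. 83 (2019).

\bibitem[GKL]{GKL} P. Galashin, S. Karp and T. Lam, \emph{Regularity theorem for totally nonnegative flag varieties}, J. Amer. Math. Soc. 35 (2022).

\bibitem[GS]{GS} M. Gross and B. Siebert, \emph{Intrinsic mirror symmetry}, arXiv:1909.07649.

\bibitem[Iz]{Iz} S. Izumi, \emph{A measure of integrity for local analytic algebras}, Publ. RIMS 21 (1985).

\bibitem[J]{J} S. Johnston, \emph{Comparison of non-archimedean and logarithmic mirror constructions via the Frobenius structure theorem}, arXiv preprint (2022).

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KWY]{KWY} S. Keel, L. White and T. Y. Yu, \emph{Log Calabi-Yau mirror symmetry and non-archimedean disks}, arXiv:2411.04067.

\bibitem[KX]{KX} J. Koll\'ar and C. Xu, \emph{The dual complex of Calabi-Yau pairs}, Invent. Math. 205 (2016).

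\bibitem[KY]{KY} S. Keel and T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi-Yau varieties containing a torus}, Ann. of Math. 198 (2023).

\bibitem[LT]{LT} C. Lecouvey and P. Tarrago, \emph{Central measures on multiplicative graphs, representations of Lie algebras and weight polytopes}, arXiv:1609.00138.

\bibitem[Lus]{Lus} G. Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Progr. Math. 123 (1994).

\bibitem[Man]{Man} T. Mandel, \emph{Fano mirror periods from the Frobenius structure conjecture}, arXiv:1903.12014.

\bibitem[Rees]{Rees} D. Rees, \emph{Izumi's theorem}, in Commutative algebra, MSRI Publ. 15 (1989).

\bibitem[Roc]{Roc} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem[Zh]{Zh} Q. Zhang, \emph{Rational connectedness of log $\mathbb Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

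\end{thebibliography}

\end{document}
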